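\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\al}{\alpha}
\newcommand{\del}{\delta}
\newcommand{\vphi}{\varphi}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Billiards with algebraic boundary\\ and divided phase space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A particle moves between two eccentric circles and is reflected
elastically from both. We give explicit sizes and positions of the inner
circle for which the phase space consists of just two parts: an integrable
one, and one where the Lyapunov exponent is positive almost everywhere. The
relative measure of the chaotic part can be arbitrarily close to 1. In
particular, these annular billiards have positive metric entropy.

A similar construction gives, in each dimension $d\ge3$, a bounded domain
with smooth real algebraic boundary whose billiard has positive metric
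entropy.
\end{abstract}

\section{Introduction}

Let a point particle move inside a bounded domain of $\RR^d$ and bounce off
the boundary by the mirror law; one may think of a light ray in a closed
cavity. Some trajectories may be regular, while others are chaotic, that
is, have a positive Lyapunov exponent. One wants to find domains where the
chaotic trajectories have positive measure and, if possible, to say exactly
which trajectories these are. This is the billiard case of the coexistence
problem \cite{St}.

Much is known when the boundary may have {\it singular points}. The tables
of Sinai and Bunimovich are chaotic almost everywhere \cite{CM}, and there
are chaotic tables in higher dimensions \cite{BD}. The phase space of
Bunimovich's mushroom \cite{Bun} is sharply divided into an integrable part
and a chaotic part. All these bounded tables have corners, edges, or jumps
of curvature.

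The case of a {\it smooth} boundary is harder. Such a boundary must focus
somewhere, and the focusing pieces cannot be cut off where it is
convenient. The existence of smooth convex tables with positive metric
entropy was long open \cite[Problem 2]{Gu}. Berger and Turaev \cite{BT}
created positive entropy by small perturbations of area preserving maps.
Very recently, smooth and even analytic tables with positive metric entropy
were shown to be $C^\infty$-dense among convex planar tables \cite{D}. This
is a perturbation theorem in the plane. To our knowledge, no $C^\infty$
table was known to have a sharply divided phase space, or a chaotic part of
almost full measure. Nor do we know of any bounded smooth table with
positive metric entropy in dimension $d\ge3$.

The simplest candidate is the region between two eccentric circles. It has
been studied numerically since 1982 \cite{Sa} and serves as a standard
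model in quantum chaos \cite{Bo}. Foltin \cite{Fo} and Chen \cite{Ch}
obtained positive {\it topological} entropy for tables with small inner
scatterers. For the annulus, large hyperbolic Cantor sets were constructed
in \cite{BCK}, and elliptic islands were found for many parameters in
\cite{DF,BCK}. We know of no parameter value for which the chaotic
trajectories were proved to have positive measure.

We study two questions.

(\~A) Can a planar table with smooth boundary, in particular an annulus,
have a sharply divided phase space with a large chaotic part?

(\~B) Can a bounded table with smooth boundary in $\RR^d$, $d\ge3$, have
positive metric entropy?

Both answers are affirmative. Our construction recalls the way Plakhov and Gouveia
\cite{PG} used the mushroom to maximize resistance. A conic cap sends every
ray that came through a certain window back through that window, in an
almost prescribed direction. The cap can therefore be replaced by a simple
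return map. We close the cap up to a full circle, so that the window
becomes a concentric disc. The stem, with its corners, is replaced by a
small round scatterer inside the window.

In general the cap focuses some beams leaving the scatterer back into it,
and this is what allows islands to form. Two adjustments remove all such
beams. First, the window has radius $\cos(\pi/q)$. Then $q$ reflections
return the rays tangent to the window exactly, and shift the nearby rays to
a known side. Second, the scatterer has such a size that the remaining
dangerous beams either miss it or hit it earlier. Chaos then follows by
Wojtkowski's method of cones \cite{W1,W2}. Special parameter values were
used to obtain coexistence, for a piecewise linear map, in \cite{W0}.

Section 2 turns the questions into Problems (A) and (B) and states the
answers. They are proved in Sections 3 and 4. The Conclusions list what
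remains open, and two Appendices contain technical verifications.

\section{Statement of the problem}

Let $Q\subset\RR^d$ be a compact domain with smooth boundary. The billiard
map $T$ acts on pairs $(x,v)$, where $x\in\partial Q$ and $v$ is an inward
unit vector. It preserves the probability measure
$d\nu=\mathrm{const}\cdot\cos\vphi\,dx\,dv$, where $\vphi$ is the angle
between $v$ and the normal. Call a point {\it chaotic} if
$\lim\frac1n\log\|DT^n\|>0$ there. The metric entropy is the entropy of $T$
with respect to $\nu$.

\medskip
(A) {\it Find planar tables with analytic boundary whose phase space is, up
to a null set, the union of a region foliated by invariant circles and a
set of chaotic points. Make the measure of the latter as close to 1 as
desired.}

\medskip
(B) {\it For each $d\ge3$, find a compact table in $\RR^d$ with smooth
boundary and positive metric entropy.}

\medskip
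Take an integer $q$ and put
\begin{equation}\label{par}
b=\cos\frac\pi q,\qquad \frac{3}{2q^4}\le\rho\le\frac{2}{q^4},\qquad
a=b-\rho .
\end{equation}

\begin{theorem}
Let $Q$ be the unit disc with the open disc of radius $\rho$ centered at
$(a,0)$ removed. For all sufficiently large $q$ the following holds. The
trajectories whose lines pass at a distance greater than $b$ from the
origin fill invariant circles and have measure
$(1-b)/(1+\rho)<\pi^2/(2q^2)$. Almost all other trajectories are chaotic,
and the metric entropy is positive.
\end{theorem}

\begin{theorem}
Let $d\ge3$, and let $Q$ be the unit ball of $\RR^d$ with the open
$\rho$-neighborhood of the sphere $\{|x|=a,\ x_d=0\}$ removed. For all
sufficiently large odd $q$ the metric entropy is positive.
\end{theorem}

The removed set is called the {\it scatterer}; for $d=3$ it is a solid
torus. We use two known results.

\medskip
(W) (Wojtkowski \cite{W1}.) Consider a measurable cocycle of $2\times2$
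matrices of determinant $\pm1$ over an invertible transformation preserving
a finite measure, and let the logarithm of its norm be integrable. Suppose
that a closed sector is measurably assigned to each point, and that almost
surely its image lies, apart from the origin, in the interior of the next
sector. Then the upper Lyapunov exponent is positive almost everywhere.

\medskip
(P) (Pesin's formula with singularities \cite{KS}.) Let $T$ be a $C^2$
diffeomorphism onto its image, defined outside a closed null subset $S$ of
a compact manifold, where $S$ contains the boundary. Let $T$ preserve an
absolutely continuous probability measure. Suppose that the
$\varepsilon$-neighborhood of $S$ has measure $O(\varepsilon)$, and that
$DT$, $(DT)^{-1}$, $D^2T$ are bounded by a negative power of the distance
to $S$. Then the entropy equals the integral of the sum of the positive
Lyapunov exponents.

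\medskip
Appendix 1 shows that (P) applies to our tables, that the integrability
required in (W) holds, and that it suffices to find a positive exponent for
the map of first return to the scatterer.

The symbols $o$, $O$ and $\asymp$ refer to $q\to\infty$ and are uniform in
$\rho$ and in the trajectory. Put
$$
L_0=\sin\frac\pi q,\qquad U=\frac{L_0}{q},\qquad
\mu=b^2-(a-\rho)^2=4a\rho .
$$
Since $\mu/U^2=(4+o(1))\rho q^4/\pi^2$, for large $q$ one has
\begin{equation}\label{mu}
0.6\,U^2<\mu<0.82\,U^2 .
\end{equation}

\section{Solution of Problem (A)}

{\bf 1. The cap.} By symmetry, it suffices to examine pieces of
trajectories that go counterclockwise. Let
$\mathbf e(\theta)=(\cos\theta,\sin\theta)$. An oriented chord of the unit
circle consists of the points
$$
p\,\mathbf e(\theta)+f\,\mathbf e(\theta+\pi/2),\qquad |f|\le L,
$$
where $p=\cos\psi$, $L=\sin\psi$ and $0<\psi\le\pi/2$. Thus $f$ is the
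coordinate along the chord, counted from its midpoint. Reflection in the
circle is the map $(p,\theta)\mapsto(p,\theta+2\psi)$.

Chords with $p>b$ never meet the scatterer. They form the integrable
region, whose measure is $(1-b)/(1+\rho)$. If $p<b$ and $\psi/\pi$ is
irrational, the angles $\theta+2j\psi$ are dense modulo $2\pi$, so the
particle reaches the scatterer. It remains to study the first return map.

A piece of trajectory between two successive collisions with the scatterer
is called an {\it excursion}. It runs along chords $\ell_0,\dots,\ell_n$
with a common $p<b$ and with angles $\theta_j=\theta_0+2j\psi$. Put
$$
N=\frac{2n}{L},\qquad w=\sqrt{b^2-p^2}=\sqrt{L^2-L_0^2}.
$$
An infinitesimal {\it beam} is a direction $(\del p:\del\theta)$ in the
space of lines. Its focus is at $f=\del p/\del\theta$. During the excursion
$\del p$ is preserved and $\del\theta_n=\del\theta_0-N\del p$. Call points
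$f\in\ell_0$ and $f'\in\ell_n$ {\it conjugate} if they are foci of the same
beam. This happens exactly when
\begin{equation}\label{conj}
f'-f=Nff'.
\end{equation}

\medskip
{\bf 2. The scatterer.} We ignore the null set of trajectories with
tangencies. The line $\ell_0$ meets the closed scatterer in a segment of
length $2s$, where $s=\rho\cos\vphi$. The excursion starts at one end of
this segment; let $H$ be the closed half adjacent to that end. Likewise,
let $H'\subset\ell_n$ be the half-segment, of length $s'$, adjacent to the
final point of the excursion.

Let the curvature of a wave front be positive for divergent beams. By the
mirror equation \cite{CM}, reflection from a scatterer of curvature
$\kappa$ adds $2\kappa/\cos\vphi$ to it. Here this quantity is $2/s$.
Assign to each collision the sector of outgoing beams with curvature in
$[1/s,+\infty]$; these are the beams with focus in $H$. If a beam arrives
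with its focus outside $H'$, its curvature is finite and greater than
$-1/s'$. After reflection it is finite and greater than $1/s'$, so the beam
lies in the interior of the next sector. By (W) and (P), Theorem 1 follows
from the property

\medskip
(C) {\it no point of $H$ is conjugate to a point of $H'$.}

\medskip
{\bf 3. Absence of conjugate points.} We state the main estimate with error
terms, so that it also serves in Section 4.

\begin{lemma}
For large $q$ there are no successive chords $\ell_0,\dots,\ell_n$, with
$n\ge1$ and $0\le p<b$, and numbers $f,f'$ having all of the following
properties.

\smallskip
{\rm(i)} Both $f^2$ and $f'^2$ belong to $[w^2-\mu,\,w^2]$.

\smallskip
{\rm(ii)} $f'-f=(1+o(1))Nff'$, and $ff'\ge0$ if $n=1$.

\smallskip
{\rm(iii)} If $w\le L_0$, then $\theta_0=\al$ and $\theta_n=\al'+m\pi$ with
an integer $m$, where $m$ is even or $q$ is odd, and
$$
f=-\al+o(w),\qquad f'=-\al'+o(w).
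$$
If moreover $\al'>\al$, then $f-f'\ge(1+o(1))(\al'-\al)-o(w^2)$.

\smallskip
{\rm(iv)} If $w\le L_0$, the chords $\ell_1,\dots,\ell_{n-1}$ miss the
radial intervals $a-\rho<R<b$ with polar angles $0$ and $m\pi$.
\end{lemma}

{\it Proof.} Suppose that such data exist. Note first that a chord whose
angle differs by $\beta$, $|\beta|<\pi/2$, from the polar angle of one of
the intervals in (iv) meets this interval if
\begin{equation}\label{hit}
w^2-\mu<p^2\tan^2\beta<w^2 .
\end{equation}

{\it Step 1: the chords are almost tangent to the window.} The quantity
$|f'-f|$ is at most $2\max(|f|,|f'|)$, and for $n=1$ it is at most
$\max(|f|,|f'|)$. So (ii) gives
\begin{equation}\label{min}
\min(|f|,|f'|)\le(1+o(1))\,\frac{L}{\max(n,2)} .
\end{equation}
By (i), $w^2-\mu\le(\frac14+o(1))(w^2+L_0^2)$. As $\mu=o(L_0^2)$, we get
$w\le0.6\,L_0$ and $\psi\le1.2\,\pi/q$. Hence (iii) and (iv) apply. Now
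$$
|2n\psi-m\pi|=|\al'-\al|\le1.3\,L_0<2\psi,
$$
so $m\ge1$ and $n\ge q/3$. Using (i) and (\ref{min}) again, we obtain
$w=O(U)=O(q^{-2})$.

\smallskip
{\it Step 2: the shift.} After $q$ reflections a chord is shifted by the
angle $\tau=2q\psi-2\pi>0$. Let $e=n\tau/q$. From
$w^2=\sin^2\psi-\sin^2(\pi/q)$ one finds
\begin{equation}\label{shift}
\tau=(1+o(1))\frac{w^2}{U},\qquad e=(1+o(1))\frac{Nw^2}{2},\qquad
\al'-\al=e+\frac{\pi(2n-mq)}{q}.
\end{equation}
Since $\al'-\al=o(1/q)$ and $e>0$, one has $2n\le mq$.

\smallskip
{\it Step 3: the case $2n<mq$.} Here $e\ge3/q$, while $\tau=O(q^{-2})$.
Hence $n>q$ and $N\ge5/(qw^2)$. By (\ref{min}), one of the numbers $f,f'$
is $O(qw^2)=o(w)$. By (i), $w^2-\mu\le o(w^2)$, and (\ref{mu}) yields
$w\le0.91\,U$.

Let $f=o(w)$. Then $\al=o(w)$, and the angle of $\ell_q$ modulo $2\pi$ is
$$
\beta=\al+\tau=\Big(\frac wU+o(1)\Big)w .
$$
The right inequality in (\ref{hit}) holds. The left one is trivial if
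$w^2<\mu$. Otherwise $\beta\ge0.7\,w$ by (\ref{mu}), and it holds again.
This contradicts (iv). If $f'=o(w)$, the same argument applies to
$\ell_{n-q}$, with $\beta=\al'-\tau$.

\smallskip
{\it Step 4: the case $2n=mq$.} By the parity condition, $n=kq$ with an
integer $k\ge1$, and $\al'-\al=e=k\tau$. Since $w^2=o(e)$, property (iii)
gives $f-f'\ge(1+o(1))e$. Put $x=f/w$ and $y=-f'/w$. Then $x+y>0$, and (ii)
and (\ref{shift}) give $xy\ge\frac12-o(1)$. Therefore both $x$ and $y$ lie
in $[\frac12-o(1),\,1]$.

By (iii), $f-f'=e+o(w)$, which now means that $f-f'=(1+o(1))e$.
Consequently,
$$
xy=\tfrac12+o(1),\qquad \frac{kw}{U}=x+y+o(1).
$$
The inequalities $2\sqrt{xy}\le x+y\le1+xy$ then give
\begin{equation}\label{range}
\sqrt2-o(1)\le\frac{kw}{U}\le\frac32+o(1).
\end{equation}

Let $k=1$. By (i), $w^2-\mu\le xy\,w^2$, so
$w^2\le(2+o(1))\mu<1.7\,U^2$. This contradicts (\ref{range}).

Let $k\ge2$. Then (\ref{range}) gives $w^2\le(\frac9{16}+o(1))U^2<\mu$. The
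chord with number $q\lfloor k/2\rfloor$ has angle $\beta=(1-t)\al+t\al'$
modulo $2\pi$, where $\frac13\le t\le\frac12$. Since $\al=-xw+o(w)$ and
$\al'=yw+o(w)$, one has $|\beta|\le0.6\,w$. So (\ref{hit}) holds, contrary
to (iv). \hfill$\square$

\medskip
Suppose now that $f\in H$ and $f'\in H'$ are conjugate. Both points lie at
a distance between $a-\rho$ and $b$ from the origin, which is (i). Equation
(\ref{conj}) is the first part of (ii). If $n=1$ and $ff'<0$, it implies
$1/|f|+1/|f'|=2/L$, which is impossible because $|f|,|f'|<L$. Property (iv)
holds by the definition of an excursion.

To check (iii), let $w\le L_0$ and put $h=b-p=(\frac12+o(1))w^2$. Let
$\al,\al'\in(-\pi,\pi]$ be the angles $\theta_0,\theta_n$ reduced modulo
$2\pi$, so that $m$ is even. As $\ell_0$ meets the scatterer,
$a(1-\cos\al)<h$, whence $\al=O(w)$. Further,
$$
s^2=\rho^2-(p-a\cos\al)^2\le2\rho h=o(w^2).
$$
The same estimates hold for $\al'$ and $s'$. Since
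$$
H=[-a\sin\al,\ -a\sin\al+s],\qquad H'=[-a\sin\al'-s',\ -a\sin\al'],
$$
we get $f=-\al+o(w)$, $f'=-\al'+o(w)$ and $f-f'\ge a(\sin\al'-\sin\al)$.
This gives (iii), and we have a contradiction with Lemma 1. Thus (C) is
true, and Theorem 1 is proved.

\section{Solution of Problem (B)}

{\bf 1. Reduction.} Let first $d=3$, and let $r,z$ be cylindrical
coordinates. The angular momentum $J$ about the $z$-axis is conserved. We
consider only the values $J$ for which
\begin{equation}\label{J}
q^{-13/5}\le4\arccos J-\pi\le2q^{-13/5}.
\end{equation}
They fill an interval slightly to the left of $1/\sqrt2$. Collisions with
the scatterer having such $J$ form a set of positive measure, and we shall
prove that almost all of them are chaotic.

For fixed $J$, the point $(r,z)$ moves in the potential $J^2/(2r^2)$. The
scatterer becomes the disc $G<0$, where
$$
G=\tfrac12\big((r-a)^2+z^2-\rho^2\big).
$$
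Near this disc the reduced trajectories are geodesics of the Jacobi metric
$$
g=(1-J^2/r^2)(dr^2+dz^2),
$$
and they are reflected by the mirror law. The words ``beam'', ``focus'' and
``conjugate'' now refer to the reduced motion. The mirror equation holds in
the metric $g$, with $\kappa$ the geodesic curvature of the circle $G=0$.

Take the sector of outgoing beams with curvature in
$[\kappa/\cos\vphi,+\infty]$. Let $2s$ be the length of the segment that
the backward extension of the outgoing line in $\RR^3$ cuts from the
scatterer, starting at the collision point. The beams of the sector have
foci in a part $H$ of this segment, which extends from the collision point
to within $O(s^2)$ of the midpoint (Appendix 2). Define $H'$ symmetrically
at the end of the excursion. As in Section 3, strict invariance of the
sectors follows from (C).

An excursion lies in a plane through the origin and runs along chords
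$\ell_0,\dots,\ell_n$ of a great circle; now $n=0$ is possible. We keep the
notation of Section 3 and measure polar angles from the line where this
plane meets $z=0$. The inclination $i$ of the plane satisfies $\cos i=J/p$.
In particular, $p\ge J$ and $2\psi\le\pi/2+o(1)$. We discard the null set
of excursions with $\sin i=0$ or $\sin i=\rho/a$.

The point $f$ of the chord $(p,\theta)$ has polar coordinates and height
$$
R=\sqrt{p^2+f^2},\qquad u=\theta+\arctan(f/p),\qquad z=R\sin i\sin u .
$$
It is a focus of a beam if $\del R=\del z=0$ for a suitable $\del f$. The
first equation gives $\del\arctan(f/p)=-\del p/f$. Also,
$\del\log\sin i=c\,\del p$ with $c=(\cot^2 i)/p$. So the beam with this
focus is
$$
(\del p:\del\theta)=(f\cos u\,:\,\cos u-cf\sin u);
$$
by continuity the formula also covers $f=0$ and $\cos u=0$. We still have
$\del\theta_n=\del\theta_0-N\del p$. Hence conjugate points $f,f'$, with
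polar angles $u,u'$, satisfy
\begin{equation}\label{conj3}
(Nff'+f-f')\cos u\cos u'=c\,ff'\sin(u'-u).
\end{equation}
Suppose that (\ref{conj3}) holds for some $f\in H$ and $f'\in H'$. We
distinguish two cases.

\medskip
{\bf 2. The case $\sin^3i\ge\rho\log q$.} We verify the hypotheses of
Lemma 1. In the scatterer, $|\sin u|\le\rho/(a\sin i)$. Hence $u$ and $u'$
are $O(\rho^{2/3})$ modulo $\pi$, and both $c\tan u$ and $c\tan u'$ are
$O(1/\log q)$. Equation (\ref{conj3}) becomes
$$
f'-f=(N+o(1))ff'.
$$

If $n=0$, then $0<u'-u<2\psi$, so the two points are at distance
$O(\rho^{2/3})$ from each other. But $G$ is strictly convex along the line
near the scatterer (Appendix 2), so the particle cannot leave the scatterer
between them. Thus $n\ge1$ and $N\ge2$.

If $n=1$ and $ff'<0$, then $f>0>f'$, and
$$
2\psi\ge u'-u\ge2\big(\arccos p-\arccos(p/b)\big)\ge2p(1-b)\asymp q^{-2}.
$$
This is impossible, since $u'-u=O(q^{-8/3})$ modulo $\pi$. So (ii) holds.

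Properties (i) and (iv) hold for the same reasons as in the plane. Property
(iii) is checked in Appendix 2; its parity condition is satisfied because
$q$ is odd. Lemma 1 gives a contradiction.

\medskip
{\bf 3. The case $\sin^3i<\rho\log q$.} Put $\Delta=4\psi-\pi$. Two
reflections shift a chord by $\Delta$ modulo $\pi$. One has $p=J+O(i^2)$
and $i^2=o(q^{-13/5})$, so (\ref{J}) shows that $\Delta$ is positive and
$\Delta\asymp q^{-13/5}$. Put also
$\eta=\psi-\arccos(p/a)\asymp q^{-2}$. The interval (\ref{J}) was chosen to
ensure that
\begin{equation}\label{scales}
\rho+i^2=o(\Delta),\qquad \Delta=o(\eta),\qquad \Delta^4/\rho^2=o(\eta).
\end{equation}
The numbers $p$, $L$, $|f|$, $|f'|$ all equal $1/\sqrt2+o(1)$. Rewrite
(\ref{conj3}) as
\begin{equation}\label{center}
P\,p\tan^2i\,\cos u\cos u'=\sin(u'-u),\qquad P=N-\frac1f+\frac1{f'}.
\end{equation}
Here $P=O(n+1)$ always, and $P\ge n$ when $n\ge2$.

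Each chord crosses the shell $a-\rho\le R\le b$ along two segments of
length $O(\rho)$. Call them {\it gates}; the {\it type} of a gate is the
sign of $f$ on it. From one gate to the next, the polar angle at $R=a$
increases alternately by
$$
\frac\pi2+\frac\Delta2-2\eta\ \ \text{(along a chord)}\qquad\text{and}\qquad
2\eta\ \ \text{(across a reflection)}.
$$
Within a gate the polar angle varies by $O(\rho)$. Let the excursion start
in gate number $0$ and end in gate number $t$. By the convexity of $G$, one
has $t\ge1$.

Suppose that $t\le4$. Modulo $\pi$ and up to $O(\rho)$, the difference
$u'-u$ is one of the numbers $2\eta$, $\pi/2+o(1)$, $\Delta-2\eta$,
$\Delta$. So the right side of (\ref{center}) is at least $\Delta/2$ in
absolute value. The left side is $O(i^2)$, which contradicts
(\ref{scales}).

Suppose that $t\ge5$. Then $n\ge2$, and gates number $4$ and $t-4$ miss the
scatterer. If $\sin i<\rho/a$, the whole circle $R=a\sqrt{1-\rho^2/a^2}$ in
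the plane of motion lies in the scatterer, and no gate can miss it. So
$\sin i>\rho/a$. Define $u_*\in(0,\pi/2)$ by
$\sin u_*=\rho/(a\sin i)$. The plane cuts the scatterer in two opposite
connected pieces, on one of which the polar angle ranges over
$(-u_*,u_*)$.

A gate of a given type meets this piece exactly when
$\theta=u\mp\arccos(p/R)$ for some point $(R,u)$ of the piece. These values
of $\theta$ form an interval $I$. Up to $O(\rho)$, its endpoints are those
of the interval $(-u_*,u_*)$ shifted by $\mp\arccos(p/a)$. Modulo $\pi$,
the angle $\theta_0$ lies in the interval $I$ for the initial gate, and
$\theta_0+\Delta$ does not. Likewise, $\theta_n$ lies in the interval for
the final gate, and $\theta_n-\Delta$ does not. Reducing $u,u'$ modulo
$\pi$ to $[-u_*,u_*]$, we obtain
$$
u\ge u_*-\Delta-O(\rho),\qquad u'\le-u_*+\Delta+O(\rho).
$$

If $u_*\ge2\Delta$, then $u>0>u'$. The left side of (\ref{center}) is
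positive and the right side is negative, a contradiction.

If $u_*<2\Delta$, then $1/i=O(\Delta/\rho)$ and $u'-u=O(\Delta)$ modulo
$\pi$. Equation (\ref{center}) gives
$n=O(\Delta/i^2)=O(\Delta^3/\rho^2)$, so that $n\Delta=o(\eta)$. On the
other hand, adding up the increments between the gates, we find that modulo
$\pi$
$$
u'-u=k\,\frac{\pi+\Delta}{2}+2\epsilon\eta+O(\rho),
\qquad\text{where}\quad \epsilon=n-k\in\{-1,0,1\}.
$$
This forces $k$ to be even and $\epsilon=0$. Thus the initial and final
gates have the same type, and $\theta_n=\theta_0+(n/2)\Delta$ modulo $\pi$.
The shift $(n/2)\Delta$ and the length of $I$ are $o(1)$, and both angles
lie in $I$. So the intermediate angle $\theta_0+\Delta$ also lies in $I$,
which is again a contradiction.

\medskip
{\bf 4. End of the proof.} We have established (C). By (W) and Appendix 1,
almost all collisions with the scatterer that satisfy (\ref{J}) are
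chaotic.

Let now $d>3$, and let $J$ be the magnitude of the angular momentum of the
first $d-1$ coordinates. The first $d-1$ components of the position and the
velocity span a plane. The trajectory stays in the sum of this plane and
the $x_d$-axis, where it is a trajectory of the three-dimensional table.
The quotient map by rotations about the axis is a submersion for $J\ne0$,
and its image is the same reduced space as for $d=3$. Therefore the
exceptional null set remains null, and chaotic points again have positive
measure. By (P), Theorem 2 is proved.

\section{Conclusions}

The sharply divided phase space of the mushroom does not require
singularities of the boundary: two circles suffice. In the tables of
Theorem 1 the scatterer has radius of order $q^{-4}$, yet the only regular
part of positive measure is a whispering gallery, of measure of order
$q^{-2}$.

Step 4 of Lemma 1 explains the size of the scatterer. The inequality
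$\mu<U^2$ prevents a beam from being refocused on it after $q$ reflections.
The inequality $\mu>\frac9{16}U^2$ makes it intercept the beams that would
be refocused after $2q,3q,\dots$ reflections.

Several questions remain. We have not proved that the chaotic part is
ergodic, and we have not computed the least admissible $q$. The radius
$\rho$ ranges over an interval, but the equality $a+\rho=\cos(\pi/q)$ is
used exactly, so we do not obtain an open set of annuli. For $d\ge3$ we
obtain one positive exponent on a small part of the phase space. Finally,
our tables are not convex, and we do not know of a smooth convex example in
dimension $d\ge3$.

\section*{Appendix 1}

The boundary of each of our tables is a compact nonsingular real algebraic
hypersurface, so the phase space and the map $T$ are semialgebraic. Let $S$
be the closure of the set where the present or the next collision is
tangential. It is a semialgebraic null set and hence has positive
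codimension. So its $\varepsilon$-neighborhood has measure
$O(\varepsilon)$. The norms of $DT$, $(DT)^{-1}$ and $D^2T$ are continuous
semialgebraic functions outside $S$. By the \L ojasiewicz inequality, they
are bounded by a negative power of the distance to $S$. Thus (P) applies.

Beams are described by Jacobi coordinates, that is, by transversal
displacement and variation of direction. In these coordinates a free flight
has a bounded matrix, and a reflection has norm $O(1/\cos\vphi)$ for a
fixed table. The same bound holds for the passage between Jacobi
coordinates and coordinates in the phase space. As $\log\cos\vphi$ is
integrable, the Lyapunov exponents in the two systems coincide.

The logarithm of the norm of the derivative of the return map is at most
the sum of the corresponding logarithms along the excursion. This sum is
integrable by Kac's formula. The mean return time is finite almost
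everywhere, so a positive exponent of the return map gives a positive
exponent of $T$.

In Section 4, a reduced Jacobi field at the scatterer is the image of a
spatial Jacobi field with $\del J=0$. The corresponding linear map is
surjective and depends continuously on a point of a compact set. Hence the
norm of the reduced derivative, over any number of returns, is at most a
constant times the norm of the spatial one. Together with Fubini's theorem,
this gives the integrability in (W) for almost every $J$. It also shows
that a positive reduced exponent gives a positive exponent of $T$.

\section*{Appendix 2}

{\bf The segment $H$.} Near the disc $G\le0$ the metric $g$ is conformally
Euclidean, with factor $\frac12+o(1)$ and bounded derivatives. At distance
$\xi$ from the center of the disc, the $g$-Hessian of $G$ equals
$dr^2+dz^2+O(\xi)$. So along a geodesic near the disc, $G''$ is bounded
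below by a positive constant and $G'''$ is bounded. The same is true in the
parameter $f$, since $d^2G/df^2=1-J^2/r^2+(r-a)J^2/r^3$.

Consider a geodesic chord of the disc, of $g$-length $2l$. At its final
point let $v$ be its unit tangent, and let $\mathbf t$ be the unit tangent
to the circle that is nearest to $v$. Since $G$ vanishes at both ends,
$$
|\nabla G|\cos\vphi=l\,\mathrm{Hess}\,G(v,v)+O(l^2).
$$
In particular, $\rho\cos\vphi\asymp l$. By conformality, the form
$dr^2+dz^2$ takes equal values on $v$ and $\mathbf t$. Hence
$$
\mathrm{Hess}\,G(v,v)-\mathrm{Hess}\,G(\mathbf t,\mathbf t)
=O(\rho\,|v-\mathbf t|)=O(l).
$$
As $\kappa=\mathrm{Hess}\,G(\mathbf t,\mathbf t)/|\nabla G|$, we obtain
$\cos\vphi/\kappa=l+O(l^2)$.

The Gaussian curvature of $g$ is bounded. So, by the Jacobi equation, the
outgoing beams with curvature in $[\kappa/\cos\vphi,+\infty]$ have foci at
distances from $0$ to $l+O(l^2)$ behind the collision point. Passing from
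$g$-length to the parameter $f$ moves the midpoint of the chord by
$O(l^2)$. This proves the description of $H$ given in Section 4.

\medskip
{\bf Property (iii).} Let $w\le L_0$. Then $p=1+o(1)$,
$\sin^2i=\frac12+o(1)$, and $h=b-p=O(w^2)$. In terms of the latitude
$\lambda$, given by $\sin\lambda=\sin i\sin u$, one has
$$
-2G+2aR(1-\cos\lambda)=\rho^2-(R-a)^2 .
$$
At points of $\ell_0$ or $\ell_n$ that lie in the scatterer, $p\le R\le b$,
so the right side is at most $2\rho h$. Both terms on the left are
nonnegative there. It follows that $u=o(w)$ modulo $\pi$ and, by the
convexity of $G$, that $s^2$ and $s'^2$ are $O(\rho h)=o(w^2)$.

Choose the polar axis so that $u=o(w)$, and the integer $m$ so that
$u'=m\pi+o(w)$. Put $\al=\theta_0$ and $\al'=\theta_n-m\pi$. The relation
$u=\theta+\arctan(f/p)$ gives $f=-\al+o(w)$ and $f'=-\al'+o(w)$.

Let $\Gamma(\theta,f)$ be the value of $G$ at the point $f$ of the chord
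$(p,\theta)$. For $\theta,f=O(w)$ this point is $o(1)$-close to the point
$(a,0)$ of the plane of motion. The restriction of $G$ to the plane has
gradient $o(1)$ and Hessian $\mathrm{diag}(1,\frac12)+o(1)$ there. Hence
$$
\Gamma_{ff}=\tfrac12+o(1),\qquad \Gamma_{f\theta}=\tfrac12+o(1),
$$
and $\Gamma_f(0,0)=0$ by symmetry. So for $|\theta|\le2w$ the function
$\Gamma(\theta,\cdot)$ has a unique minimum point $\sigma(\theta)$ in
$[-3w,3w]$, and $d\sigma/d\theta=-1+o(1)$.

The midpoint of the segment that $\ell_0$ cuts from the scatterer is
$\sigma(\al)+O(s^2)$. By central symmetry, the midpoint for $\ell_n$ is
$\sigma(\al')+O(s'^2)$. Therefore $f\ge\sigma(\al)-o(w^2)$ and
$f'\le\sigma(\al')+o(w^2)$. For $\al'>\al$ this gives
$$
f-f'\ge(1+o(1))(\al'-\al)-o(w^2),
$$
as required.

\begin{thebibliography}{99}

\bibitem{St} J.-M. Strelcyn. {\it The ``coexistence problem'' for
conservative dynamical systems: a review}. Colloq. Math. {\bf 62}, 331--345
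(1991).

\bibitem{CM} N. Chernov and R. Markarian. {\it Chaotic billiards}. Amer.
Math. Soc. (2006).

\bibitem{BD} L. A. Bunimovich and G. Del Magno. {\it Semi-focusing
billiards: hyperbolicity}. Comm. Math. Phys. {\bf 262}, 17--32 (2006).

\bibitem{Bun} L. A. Bunimovich. {\it Mushrooms and other billiards with
divided phase space}. Chaos {\bf 11}, 802--808 (2001).

\bibitem{Gu} E. Gutkin. {\it Billiard dynamics: an updated survey with the
emphasis on open problems}. Chaos {\bf 22}, 026116 (2012).

\bibitem{BT} P. Berger and D. Turaev. {\it On Herman's positive entropy
conjecture}. Adv. Math. {\bf 349}, 1234--1288 (2019).

\bibitem{D} {\it Density of positive metric entropy in convex billiards}.
Preprint, arXiv:2612.45986.

\bibitem{Sa} N. Sait\^o, H. Hirooka, J. Ford, F. Vivaldi, and G. H. Walker.
{\it Numerical study of billiard motion in an annulus bounded by
non-concentric circles}. Physica D {\bf 5}, 273--286 (1982).

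\bibitem{Bo} O. Bohigas, D. Boos\'e, R. Egydio de Carvalho, and V.
Marvulle. {\it Quantum tunneling and chaotic dynamics}. Nucl. Phys. A
{\bf 560}, 197--210 (1993).

\bibitem{Fo} C. Foltin. {\it Billiards with positive topological entropy}.
Nonlinearity {\bf 15}, 2053--2076 (2002).

\bibitem{Ch} Y.-C. Chen. {\it On topological entropy of billiard tables
with small inner scatterers}. Adv. Math. {\bf 224}, 432--460 (2010).

\bibitem{BCK} R. B. Batista, M. J. Dias Carneiro, and S. Oliffson
Kamphorst. {\it Hyperbolicity and abundance of elliptical islands in
annular billiards}. Ergodic Theory Dynam. Systems {\bf 43} (2023).

\bibitem{DF} C. P. Dettmann and V. Fain. {\it Linear and nonlinear
stability of periodic orbits in annular billiards}. Chaos {\bf 27}, 043106
(2017).

\bibitem{PG} A. Plakhov and P. Gouveia. {\it Problems of maximal mean
resistance on the plane}. Nonlinearity {\bf 20}, 2271--2287 (2007).

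\bibitem{W1} M. Wojtkowski. {\it Invariant families of cones and Lyapunov
exponents}. Ergodic Theory Dynam. Systems {\bf 5}, 145--161 (1985).

\bibitem{W2} M. Wojtkowski. {\it Principles for the design of billiards
with nonvanishing Lyapunov exponents}. Comm. Math. Phys. {\bf 105},
391--414 (1986).

\bibitem{W0} M. Wojtkowski. {\it A model problem with the coexistence of
stochastic and integrable behaviour}. Comm. Math. Phys. {\bf 80}, 453--464
(1981).

\bibitem{KS} A. Katok and J.-M. Strelcyn, with F. Ledrappier and F.
Przytycki. {\it Invariant manifolds, entropy and billiards; smooth maps
with singularities}. Lecture Notes in Math. {\bf 1222}, Springer (1986).

\end{thebibliography}
\end{document}
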